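\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\da}{\partial_a}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
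\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Sharp uniqueness class for the focusing cubic NLS]
{The sharp uniqueness class for the focusing cubic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast solutions of the one-dimensional focusing cubic
nonlinear Schr\"odinger equation (NLS) may grow in space before uniqueness
is lost. Distributional solutions with
$\int_0^T\int_{-R}^R|u|^2\,dx\,dt=O(m(R))$ are determined by their initial data
if and only if $\int^\infty R^2/m(R)\,dR=\infty$. No regularity is assumed
beyond local integrability of the nonlinearity. If the integral converges, the
class contains a nonzero smooth solution that vanishes for $t\le0$.
As an application, a periodic datum outside $L^2(\T)$ has no solution, periodic
or not, in any of the uniqueness classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SEC:1}

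\subsection{Weak solutions of the focusing cubic NLS on $\T$ and $\R$}
This paper concerns the focusing cubic nonlinear Schr\"odinger equation (NLS):
\begin{equation}\label{NLS}
\begin{cases}
i\dt u+\dx^2u+2|u|^2u=0\\
u|_{t=0}=u_0,
\end{cases}
\qquad (t,x)\in[0,T]\times\R.
\end{equation}
The problem on $\T=\R/(2\pi\mathbb Z)$ is included by regarding $u_0$ as a
periodic distribution on the line.

Global well-posedness in $L^2$ is due to Tsutsumi \cite{Tsutsumi} on $\R$ and to
Bourgain \cite{BO} on $\T$. Below $L^2$ the two geometries differ.
Harrop-Griffiths--Killip--Vi\c{s}an \cite{HGKV} extended the flow continuously to
$H^s(\R)$ for all $s>-\frac12$. In contrast, Guo--Oh \cite{GO} proved that
data in $H^s(\T)\setminus L^2(\T)$, $-\frac18<s<0$, have no solution that is a
limit of smooth periodic solutions in $C([-T,T];H^s(\T))$.
All these results concern solutions selected in advance. They belong to an
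auxiliary space or come from an approximation, and their behavior at infinity is
prescribed. We ask to what extent the equation itself determines the solution.

Within a given function space, this is Kato's problem of unconditional
uniqueness \cite{Kato}. On $\T$, it was solved in $H^{1/6}$ by Guo--Kwon--Oh
\cite{GKO}, in $\mathcal FL^{3/2}$ by Oh--Wang \cite{OW}, and in Lebesgue
classes of exponent $p>3$ by Herr--Sohinger \cite{HS}. See \cite{CHKP} for sums
of periodic and decaying data. If the cubic term is only defined in a generalized
sense, uniqueness fails in $H^s(\T)$ for $s<0$ by Christ \cite{Christ}, and
for $s<\frac16$ by Peng \cite{Peng}. Global solutions for classes of data
without decay were recently constructed in \cite{KWXZ} and, for the defocusing
sign, in \cite{Klaus}. The result closest to ours is for KdV:
Chapouto--Killip--Vi\c{s}an \cite{CKV} proved that its bounded solutions are
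unique. See also \cite{LY}.

For the heat equation, the role of spatial infinity has long been understood.
Tychonoff \cite{Tych} found a nonzero solution with zero data, and T\"acklind
\cite{Tack} characterized the growth rates that exclude such solutions. See
\cite{Gri} for a formulation in terms of space-time $L^2$-norms. Our main
result is the corresponding characterization for \eqref{NLS}.

By a \emph{distributional solution} on $[0,T]$, we mean a function $u$ that
belongs to $L^3((0,T)\times(-R,R))$ for every $R$ and satisfies the equation in
$\mathcal D'((0,T)\times\R)$. Since $\dt u\in L^1((0,T);H^{-2}_{\rm loc})$, it
has a representative in $C([0,T];H^{-2}_{\rm loc})$, and $u(t)$ always
refers to this representative. Given a non-decreasing function
$m:[1,\infty)\to(0,\infty)$, let $\U_m(T)$ be the set of distributional
solutions on $[0,T]$ with
\begin{equation}\label{class}
\int_0^T\int_{-R}^R|u(t,x)|^2\,dx\,dt=O(m(R))\qquad\text{as }R\to\infty.
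\end{equation}

\begin{theorem}[Sharp uniqueness class]\label{THM:1}
Let $m:[1,\infty)\to(0,\infty)$ be non-decreasing.
\begin{itemize}
\item[\textup{(i)}] Suppose that
\begin{equation}\label{Osgood}
\int_1^\infty\frac{R^2}{m(R)}\,dR=\infty.
\end{equation}
If $T>0$ and $u,\wt u\in\U_m(T)$ satisfy $u(0)=\wt u(0)$, then $u=\wt u$.

\item[\textup{(ii)}] Suppose that \eqref{Osgood} fails. Then the equation in
\eqref{NLS} has a solution $u\in C^\infty(\R\times\R)$ that vanishes for
$t\le0$ and is a nonzero element of $\U_m(T)$ for every $T>0$. Moreover,
\[
\sup_{t\in\R,\ x\ge-R}|u(t,x)|\les R^{-3}m(R)^2\qquad\text{for }R\ge1.
\]
\end{itemize}
\end{theorem}

Thus $m(R)=R^3\log(1+R)$ defines a uniqueness class, while
$m(R)=R^3\log^{1+\eps}(1+R)$ does not. Part (i) covers all bounded solutions, and
all solutions with $|u(t,x)|\les1+|x|$. The initial datum is only a
distribution, and the local assumption $u\in L^3$ is needed just to write the
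equation. Part (ii) gives smooth solutions with zero data and
$|u(t,x)|\les(1+|x|)^{3+\eps}$. This is a nonlinear effect, since the linear
Schr\"odinger equation has uniqueness even for Gaussian growth \cite{GS}.

For the focusing sign, Theorem \ref{THM:1} removes from the non-existence theorem
of \cite{GO} the approximation hypothesis, the restriction on $s$, and the
periodicity of the solution.

\begin{corollary}[Non-existence below $L^2$]\label{COR:1}
Let $u_0\in\mathcal D'(\T)$ and let $m$ satisfy \eqref{Osgood}. If
$u\in\U_m(T)$ and $u(0)=u_0$, then $u_0\in L^2(\T)$ and $u$ is the periodic
solution constructed in \cite{BO}.
\end{corollary}

\subsection{A parabolic inequality for pairs of solutions}\label{SUBSEC:1.2}
We do not estimate the difference $u-\wt u$. Instead, we compare the
fundamental matrices $\Psi$ and $\wt\Psi$ of the Lax pair \cite{ZS,AKNS} for the
two solutions. They are entire functions of the spectral parameter
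$z=\ka+i\eta$, and they agree at $t=0$. The main observation is that
\[
U=\log\big(|\Psi\wt\Psi^{-1}|/\sqrt2\big),
\]
where $|\cdot|$ is the Hilbert--Schmidt norm, is a subsolution of a heat
equation with drift:
\begin{equation}\label{heat0}
\dt U+4\eta\,\dx U-\nu\,\dx^2U\le\frac2\nu\big(|u|+|\wt u|\big)^2,
\qquad 0<\nu\le1.
\end{equation}
The right-hand side contains no derivative of the solutions, no cubic term, and
no $z$. Hence \eqref{class} controls $U$ near the real $z$-axis. The function
$U$ is also subharmonic in $z$, grows at most quadratically, and vanishes on
the imaginary axis. Quadratic growth is the borderline case of the
Phragm\'en--Lindel\"of principle in a quadrant. The condition \eqref{Osgood}
makes the controlled region wide enough to force $U=0$.

For Part (ii), we insert a null solution of the linear Schr\"odinger equation into
the Marchenko equation. For the focusing sign, this equation is solvable for
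arbitrarily large kernels. A variational formula for the mass then converts the
super-exponential growth of the linear solution into the bound \eqref{class}.

Several ingredients have precedents. Mollifying a weak solution and measuring
distances through the Lax operator is the strategy of \cite{CKV}, and a
geometric distance for weak solutions of a related flow appears in
Jerrard--Smets \cite{JS}. Deducing uniqueness from the growth of an entire
function is familiar from Borg--Marchenko theory \cite{Ben}. Cohen--Kappeler
\cite{CK} used a linear null solution to obtain non-uniqueness for KdV in a
region near $t=0$. The algebra in Section \ref{SEC:Hankel} is the classical
dressing method \cite{ZS2}, in the Hankel operator form of P\"oppe \cite{Pop}.
To our knowledge, the inequality \eqref{heat0}, the threshold \eqref{Osgood},
and the estimates proving its sharpness are new.

\begin{remark}
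The threshold has a heuristic explanation. A disturbance of amplitude and
frequency $\xi$ crosses the region $|x|\sim R$ in time $R/\xi$, and
contributes $R^2\xi$ to \eqref{class}. The crossing therefore takes time at least
$R^3/m(R)$. The sum of these times over dyadic $R$ is infinite exactly when
\eqref{Osgood} holds.
\end{remark}

\begin{remark}
The solutions in \cite{Tsutsumi} belong to $\U_m(T)$ with $m(R)=R$. By the local
smoothing estimate in \cite{HGKV}, so do the solutions constructed there for data
in $H^s(\R)$, $-\frac16\le s<0$. By Theorem \ref{THM:1}\,(i), they are unique
among all distributional solutions with $m(R)=R^3$, whether or not these decay.
In the other direction, the Hasimoto transform \cite{Has} turns the solution in
Theorem \ref{THM:1}\,(ii) into a smooth vortex filament that is straight for
$t\le0$ and bends at arbitrarily small positive times.
\end{remark}

\begin{remark}
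Both parts of the proof use the focusing sign, and we make no claim about the
defocusing equation. Also, the theorem is sharp for the classes \eqref{class}.
For pointwise classes $|u|\les(1+|x|)^\gamma$, it gives uniqueness for
$\gamma\le1$ and non-uniqueness for $\gamma>3$, and leaves the intermediate
range open.
\end{remark}

Section \ref{SEC:notations} fixes notation. We derive \eqref{heat0} in Section
\ref{SEC:Lax} and prove Theorem \ref{THM:1}\,(i) in Section \ref{SEC:unique}.
Sections \ref{SEC:Hankel} and \ref{SEC:nonunique} are devoted to Theorem
\ref{THM:1}\,(ii), and Section \ref{SEC:nonexist} to Corollary \ref{COR:1}.

\section{Notations}\label{SEC:notations}

The notation $a\les b$ stands for $a\le Cb$. For $2\times2$ matrices, we set
$\jb{X,Y}=\operatorname{tr}(XY^*)$ and $|X|=\jb{X,X}^{1/2}$, and $\|X\|$ is the
operator norm. Throughout, $\ka=\Re z$ and $\eta=\Im z$. We fix
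$\rho\in C_c^\infty((-1,1))$ with $\rho\ge0$ and $\int\rho=1$, and write
$\rho_\ell(x)=\ell^{-1}\rho(x/\ell)$. The equation is invariant under
translations and under $u(t,x)\mapsto\cj{u(-t,x)}$, so uniqueness forward in time
implies uniqueness backward in time.

We use the following form of the Carleman--Tsuji estimate for harmonic measure.
See \cite[Theorem III.67]{Tsuji} or \cite[Chapter 8]{Hayman}.

\begin{lemma}\label{LEM:Tsuji}
Let $w\ge0$ be continuous and subharmonic on $\C$, and let
$\theta:[1,\infty)\to(0,2\pi)$ be measurable. Suppose that for each $r\ge1$, the
set $\{\vartheta\in[0,2\pi):w(re^{i\vartheta})>0\}$ has measure at most
$\theta(r)$. Then, for $z_0\in\C$ and $r\ge r_0:=2|z_0|+1$,
\[
w(z_0)\les\exp\Big(-\pi\int_{r_0}^r\frac{ds}{s\,\theta(s)}\Big)
\max_{|z|=2r}w(z).
\]
\end{lemma}

\section{The Lax pair and the parabolic inequality}\label{SEC:Lax}

Given a complex-valued function $u$, set
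\[
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
Q=Q(u)=\begin{pmatrix}0&u\\-\cj u&0\end{pmatrix},
\]
and
\[
A=zJ+Q,\qquad B=(2iz^2+i|u|^2)J+2izQ+iJ\dx Q.
\]
From $JQ=-QJ$ and $Q^2=-|u|^2I$, we obtain
\begin{equation}\label{curv}
\dt A-\dx B+[A,B]=Q\big(\dt u-i\dx^2u-2i|u|^2u\big).
\end{equation}
The matrices $Q$ and $iJ\dx Q$ are skew-Hermitian. Hence
\begin{equation}\label{herm}
\tfrac12(A+A^*)=\ka J,\qquad \tfrac12(B+B^*)=-4\ka\eta J+2i\ka Q.
\end{equation}
In particular, the terms $\dx u$ and $|u|^2$ are absent from \eqref{herm}.

Let $u$ be a distributional solution on $[0,T]$, and let $u_N=\rho_{1/N}*u$, with
convolution in $x$. Then $u_N$ is smooth in $x$, and its spatial derivatives are
absolutely continuous in $t$. Since $u$ is locally in $L^3$, the residual
\[
r_N:=\dt u_N-i\dx^2u_N-2i|u_N|^2u_N
=2i\big(\rho_{1/N}*(|u|^2u)-|u_N|^2u_N\big)
\]
tends to $0$ in $L^1((0,T)\times(-R,R))$ for every $R$.

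Let $A_N$ and $B_N$ be the matrices associated with $u_N$. Define $\Psi_N(t,x;z)$ by
\[
\Psi_N(0,0)=I,\qquad \dt\Psi_N=B_N\Psi_N\ \text{ on }x=0,\qquad
\dx\Psi_N=A_N\Psi_N\ \text{ everywhere}.
\]
It is entire in $z$ and has determinant $1$.

\begin{lemma}\label{LEM:frame}
We have $\dt\Psi_N=(B_N+E_N)\Psi_N$, where for every $R$,
\[
\int_0^T\sup_{|x|\le R}\|E_N(t,x;z)\|\,dt\longrightarrow0
\qquad\text{as }N\to\infty,
\]
locally uniformly in $z$.
\end{lemma}

\begin{proof}
Fix $t$ and set $\mathcal T(x,y)=\Psi_N(t,x)\Psi_N(t,y)^{-1}$. By \eqref{herm},
$\|\mathcal T(x,y)\|\le e^{|\ka||x-y|}$. The matrix $Y=\dt\Psi_N-B_N\Psi_N$
vanishes at $x=0$, and by \eqref{curv} it solves $\dx Y=A_NY+Q(r_N)\Psi_N$.
Thus $Y=E_N\Psi_N$ with
\[
E_N(t,x)=\int_0^x\mathcal T(x,y)\,Q(r_N(t,y))\,\mathcal T(y,x)\,dy .
\]
The claim follows from the convergence of $r_N$.
\end{proof}

Now let $\wt u$ be a second distributional solution with $\wt u(0)=u(0)$. We mark
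the associated objects with a tilde, and set
\[
G_N=\Psi_N\wt\Psi_N^{-1},\qquad U_N=\log\big(|G_N|/\sqrt2\big).
\]
Since $\det G_N=1$, we have $U_N\ge0$. Since $u_N(0)=\wt u_N(0)$, we have $G_N=I$ and
$U_N=0$ at $t=0$. We also write $q_N=|u_N|+|\wt u_N|$ and
$\eps_N=\|E_N\|+\|\wt E_N\|$.

\begin{proposition}\label{PROP:heat}
Let $z\in\C$ and $0<\nu\le1$. For almost every $t$ and every $x$,
\begin{align}
|\dx U_N|&\le2|\ka|,\label{H1}\\
\dt U_N+4\eta\,\dx U_N&\le2|\ka|q_N+\eps_N,\label{H2}\\
\dt U_N+4\eta\,\dx U_N-\nu\,\dx^2U_N&\le\tfrac2\nu\,q_N^2+\eps_N.\label{H3}
\end{align}
\end{proposition}

\begin{proof}
We drop the subscript $N$. Define linear operators on the space of matrices by
\[
\JJ Y=JY-YJ,\qquad \QQ Y=QY-Y\wt Q .
\]
The operator $\JJ$ is self-adjoint. It annihilates diagonal matrices, and
$\JJ^2=4$ on off-diagonal matrices. The operator $\QQ$ is skew-adjoint, has norm
at most $q$, and interchanges diagonal and off-diagonal matrices. We have
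\[
\dx G=(z\JJ+\QQ)G,\qquad \dt G=(B+E)G-G(\wt B+\wt E).
\]
Set
\[
X=G/|G|,\qquad p=\jb{\JJ X,X}\in[-2,2],\qquad V=|(\JJ-p)X|^2 .
\]
By \eqref{herm},
\begin{equation}\label{H4}
\dx U=\ka p,\qquad
\dt U\le-4\ka\eta p+2|\ka|\,|\jb{\QQ X,X}|+\eps .
\end{equation}
This gives \eqref{H1} and \eqref{H2}.

Write $X=X_d+X_o$ for the splitting into diagonal and off-diagonal parts. Since
$|p|\le2|X_o|^2$, we have $V=4|X_o|^2-p^2\ge4|X_o|^2|X_d|^2$. Therefore
\begin{equation}\label{H5}
|\jb{\QQ X,X}|\le2q\,|X_d|\,|X_o|\le q\sqrt V .
\end{equation}
Next, we have $\dx X=(z\JJ+\QQ-\ka p)X$, $\Re\jb{\dx X,X}=0$, and
$\jb{X,(\JJ-p)X}=0$. Hence
\[
\dx p=2\Re\jb{\dx X,(\JJ-p)X}=2\ka V+2\Re\jb{\QQ X,(\JJ-p)X},
\]
and so
\begin{equation}\label{H6}
\dx^2U\ge2\ka^2V-2|\ka|q\sqrt V .
\end{equation}
By \eqref{H4}, \eqref{H5}, and \eqref{H6}, the left-hand side of \eqref{H3} is at
most
\[
4|\ka|q\sqrt V-2\nu\ka^2V+\eps\le\tfrac2\nu\,q^2+\eps. \qedhere
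\]
\end{proof}

We integrate these inequalities and let $N\to\infty$. Set
\[
M(R)=\int_0^T\int_{-R}^R\big(|u|^2+|\wt u|^2\big)\,dx\,dt .
\]

\begin{proposition}\label{PROP:limit}
Let $t_1\in(0,T)$ be such that $u(t_1),\wt u(t_1)\in L^1_{\rm loc}$. Then there is a
matrix function $G(x;z)$, entire in $z$ and with $\det G=1$, that solves
\begin{equation}\label{Geq}
\dx G=z[J,G]+Q(u(t_1))\,G-G\,Q(\wt u(t_1)).
\end{equation}
For every $x_0\in\R$, the function $U(z)=\log(|G(x_0;z)|/\sqrt2)\ge0$ satisfies
\begin{align}
U(z)&\les|\ka|(1+|\eta|),\label{U1}\\
U(z)&\les|\ka|\Big(\ell+\frac\nu\ell\Big)
+\frac1{\nu\ell}\,M\big(|x_0|+4T|\eta|+\ell\big).\label{U2}
\end{align}
The implicit constants are independent of $z\in\C$, $\ell>0$, and $\nu\in(0,1]$.
\end{proposition}

\begin{proof}
Below, $o(1)$ denotes a quantity tending to $0$ as $N\to\infty$, locally uniformly
in $z$, for fixed $x_0,\ell,\nu$. Multiply \eqref{H2} by $\rho(x-x_0)$ and
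integrate over $(0,t_1)\times\R$. By \eqref{H1} and Lemma \ref{LEM:frame}, we get
\begin{equation}\label{U3}
U_N(t_1,x_0)\le2|\ka|+8T|\ka||\eta|
+2|\ka|\int_0^T\!\!\int\rho(x-x_0)\,q_N\,dx\,dt+o(1).
\end{equation}
Next, multiply \eqref{H3} by $\rho_\ell(x-x_0-4\eta(t-t_1))$ and integrate in $x$.
The first two terms give the time derivative of the weighted average of $U_N$.
After one integration by parts, \eqref{H1} bounds the third term by
$C\nu|\ka|/\ell$. Integrating in $t$ and using \eqref{H1} once more, we get
\begin{equation}\label{U4}
U_N(t_1,x_0)\le2|\ka|\ell+\frac{CT\nu|\ka|}\ell
+\frac C{\nu\ell}\int_0^T\!\!\int_{|x-x_0|\le4T|\eta|+\ell}q_N^2\,dx\,dt+o(1).
\end{equation}

By \eqref{U3} and Montel's theorem, $G_N(t_1,0;\cdot)$ converges locally uniformly
along a subsequence. We also have $u_N(t_1)\to u(t_1)$ and
$\wt u_N(t_1)\to\wt u(t_1)$ in $L^1_{\rm loc}$. By continuous dependence for linear
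ODEs, $G_N(t_1,x;z)$ then converges locally uniformly in $(x,z)$ to a solution of
\eqref{Geq}. Finally, $q_N\to|u|+|\wt u|$ in $L^2((0,T)\times(-R,R))$ for every $R$,
so \eqref{U3} and \eqref{U4} yield \eqref{U1} and \eqref{U2}.
\end{proof}

\section{Uniqueness of distributional solutions}\label{SEC:unique}

This section contains the proof of Theorem \ref{THM:1}\,(i). We may assume that
\begin{equation}\label{cubic}
m(R)\ge R^3,
\end{equation}
because replacing $m$ by $\max(m,R^3)$ preserves \eqref{Osgood}. Indeed, either
$m(R)\ge R^3$ for all large $R$, or there are arbitrarily large $R$ with
$m(R)<R^3$. For each such $R$, the interval $[R/2,R]$ contributes at least
$\frac18$ to the new integral.

Let $u,\wt u\in\U_m(T)$ satisfy $u(0)=\wt u(0)$, so that $M(R)\les m(R)$ for $R\ge1$.

\begin{lemma}\label{LEM:PL}
The function $G$ in Proposition \ref{PROP:limit} is independent of $z$, and
$|G|=\sqrt2$.
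\end{lemma}

\begin{proof}
Fix $x_0$. The function $U$ is continuous and subharmonic on $\C$. By \eqref{U1}, it
vanishes on the imaginary axis and is $O(|z|^2)$ at infinity. We show that $U=0$
for $\ka\ge0$. The other half-plane is treated in the same way.

Let $c_0=|x_0|+4T+1$ and
\[
k(\eta)=\frac{m(c_0(1+|\eta|))}{(1+|\eta|)^2}\ge1+|\eta|,
\]
where we used \eqref{cubic}. By \eqref{Osgood}, we have
$\int_0^\infty d\eta/k(\eta)=\infty$. Given $\dl\in(0,1]$, we apply \eqref{U2} with
$\ell=\dl(1+|\eta|)$ and $\nu=\dl^2$. This gives
\begin{equation}\label{P1}
U(z)\le C_1\dl\,\ka(1+|\eta|)\qquad\text{if }\ka\ge\dl^{-4}k(\eta),
\end{equation}
with $C_1$ independent of $\dl$.

Fix $\eps\in(0,1]$. By \eqref{P1} with $\dl=\eps$ and $\eta=0$,
\[
a_\eps:=\sup_{\ka\ge0}\big(U(\ka)-C_1\eps\ka\big)\in[0,\infty).
\]
For $0<\dl\le\eps$, define
\[
w=\max\big(U-C_1\eps\ka-C_1\dl\ka\eta-a_\eps,\,0\big)
\]
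in the quadrant $\ka,\eta\ge0$, and $w=0$ elsewhere. The subtracted function is
harmonic, and $w$ vanishes on the boundary of the quadrant. Hence $w$ is continuous
and subharmonic on $\C$, and $w=O(|z|^2)$ at infinity. By \eqref{P1}, $w$ also
vanishes where $\ka\ge\dl^{-4}k(\eta)$.

For $r\ge1$, let
\[
S_r=\{\eta\ge0:\ 2\dl^{-4}k(\eta)\le r\}\subset[0,r/2].
\]
If $z$ lies in the quadrant, $|z|=r$, and $\eta\in S_r$, then
$\ka\ge r/2\ge\dl^{-4}k(\eta)$, and so $w(z)=0$. These points occupy an angle of at
least $|S_r|/r$. Thus Lemma \ref{LEM:Tsuji} applies with
$\theta(r)=\frac\pi2-|S_r|/r$, for which
$\pi/\theta(r)\ge2+\frac4\pi|S_r|/r$. We obtain
\[
w(z_0)\les_{z_0}\exp\Big(-\frac4\pi\int_{r_0}^r\frac{|S_s|}{s^2}\,ds\Big)
\qquad\text{for all }r\ge r_0 .
\]
By Fubini's theorem,
\[
\int_1^\infty\frac{|S_s|}{s^2}\,ds=\frac{\dl^4}2\int_0^\infty\frac{d\eta}{k(\eta)}
=\infty .
\]
Therefore $w\equiv0$. Letting $\dl\to0$ gives $U\le C_1\eps\ka+a_\eps$ in the quadrant.
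The same argument gives this bound for $\eta\le0$.

The subharmonic function $U-C_1\eps\ka$ is thus bounded above in the right
half-plane, and it vanishes on the boundary. By the Phragm\'en--Lindel\"of principle,
$U\le C_1\eps\ka$. Since $\eps$ is arbitrary, $U=0$. Hence $|G(x_0;\cdot)|=\sqrt2$ on
$\C$, and $G(x_0;\cdot)$ is constant by Liouville's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}\,\textup{(i)}]
Proposition \ref{PROP:limit} applies for almost every $t_1$. Since $G$ does not depend
on $z$, the equation \eqref{Geq} gives $[J,G]=0$. Thus
$G=\operatorname{diag}(b,b^{-1})$, and $|G|=\sqrt2$ implies $|b|=1$. The diagonal part
of \eqref{Geq} now reads $\dx b=0$, and the off-diagonal part gives
$u(t_1)=b^2\,\wt u(t_1)$. By continuity in time and compactness of the unit circle,
we conclude that for every $t\in[0,T]$,
\begin{equation}\label{phase}
u(t)=\alpha(t)\,\wt u(t)\qquad\text{for some }\alpha(t)\in\C\text{ with }|\alpha(t)|=1.
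\end{equation}

Suppose first that $\wt u(t_*)=0$ for some $t_*\in[0,T]$. We apply \eqref{phase} to the
pair $(\wt u,0)$, forward and backward from $t_*$. It gives $\wt u\equiv0$, and hence
$u\equiv0$.

Otherwise, $\alpha(t)$ is uniquely determined and $\alpha(0)=1$. Near any given time,
there is $\varphi\in C_c^\infty(\R)$ with $\int\wt u(t)\varphi\,dx\ne0$. Hence
$\alpha=\int u\varphi\,dx\big/\int\wt u\varphi\,dx$ is absolutely continuous there. The
equation and \eqref{phase} give
\[
\frac d{dt}\int u\varphi\,dx=i\int\big(u\varphi''+2|u|^2u\,\varphi\big)dx
=\alpha\,\frac d{dt}\int\wt u\varphi\,dx
\]
for almost every $t$. Thus $\alpha'=0$ almost everywhere, and $u=\wt u$.
\end{proof}

\section{Solutions generated by Hankel operators}\label{SEC:Hankel}

In this section, we pass from the linear equation to \eqref{NLS}. No condition is
imposed as $x\to-\infty$. Here and in the next section, $\|\cdot\|$ and
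$\jb{\cdot,\cdot}$ refer to $L^2(0,\infty)$, and $\LL=i\dt+\dx^2$.

\begin{proposition}\label{PROP:Hankel}
Let $F\in C^\infty(\R\times\R)$ solve $\LL F=0$. Suppose that $F$ and all its
derivatives decay faster than any power of $x$ as $x\to+\infty$, locally uniformly in
$t$. Then there is a solution $u\in C^\infty(\R\times\R)$ of $\LL u+2|u|^2u=0$ with the
following properties.
\begin{itemize}
\item[\textup{(a)}] For each $t$, we have $u(t,\cdot)\equiv0$ if and only if
$F(t,\cdot)\equiv0$.
\item[\textup{(b)}] Given $(t,x)$ and $g\in L^1(0,\infty)\cap L^2(0,\infty)$, set
\[
\phi(a)=F(t,x+a)-\int_0^\infty F(t,x+a+b)\,g(b)\,db,\qquad a\ge0 .
\]
Then
\begin{align*}
\int_x^\infty|u(t,y)|^2\,dy&\le\|\phi\|^2+\|g\|^2,\\
|u(t,x)|&\le|\phi(0)|+\|\phi\|^2+\|g\|^2 .
\end{align*}
\end{itemize}
\end{proposition}

\begin{proof}
Let $f(a)=F(t,x+a)$, and let $H=H(t,x)$ be the Hilbert--Schmidt operator on
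$L^2(0,\infty)$ with kernel $F(t,x+a+b)$. The kernel of $H^*$ is $\cj{F(t,x+a+b)}$.
The operator
\[
\M(K,L)=(K+HL,\ L-H^*K)
\]
is the identity plus a skew-adjoint operator, so it is invertible. Define
$K(t,x,a)$ and $L(t,x,a)$ by
\begin{equation}\label{Mar}
\M(K,L)=(f,0),
\end{equation}
and set $u(t,x)=K(t,x,0)$. As $L^2$-valued functions, $K$ and $L$ are smooth in
$(t,x)$. By \eqref{Mar}, they are then smooth in $(t,x,a)$ and rapidly decreasing in
$a$, together with all derivatives. Let $H_x=\dx H$. For a function $\psi(a)$ of this
type, integration by parts gives
\begin{equation}\label{parts}
H_x\psi=\da(H\psi)=-\psi(0)f-H\da\psi .
\end{equation}
The same identity holds with $H^*$ and $\cj f$ in place of $H$ and $f$.

\smallskip\noindent
\emph{Step 1: The mass.}
Apply $\dx-\da$ to the first equation in \eqref{Mar} and $\dx$ to the second. By
\eqref{parts},
\[
\M(\dx K-\da K,\ \dx L)=(0,-u\cj f).
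\]
Conjugating \eqref{Mar} gives $\M(-\cj L,\cj K)=(0,\cj f)$. Hence $\dx L=-u\cj K$, and
in particular
\begin{equation}\label{Lx}
\dx L(t,x,0)=-|u(t,x)|^2 .
\end{equation}
Also by \eqref{Mar},
\[
L(t,x,0)=\jb{K,f}=\|K\|^2+\|L\|^2 .
\]
Since $f=\phi+Hg$, we have $\jb{K,f}=\jb{K,\phi}+\jb{L,g}$. The Cauchy--Schwarz
inequality yields
\begin{equation}\label{var}
\|K\|^2+\|L\|^2\le\|\phi\|^2+\|g\|^2 .
\end{equation}
Taking $g=0$, we see that $L(t,x,0)\to0$ as $x\to+\infty$. Thus \eqref{Lx} gives
\[
\int_x^\infty|u(t,y)|^2\,dy=\|K\|^2+\|L\|^2 .
\]
This proves (a), since $\M$ is invertible, and the first bound in (b).

\smallskip\noindent
\emph{Step 2: The equation.}
Set $Z=\LL L-2\dx\da L$. From $\LL F=0$, \eqref{parts}, and \eqref{Lx}, we have
\[
\LL(HL)=H\LL L+2H_x\dx L=HZ+2|u|^2f .
\]
Since $i\dt\cj F=\dx^2\cj F$, all terms in which a derivative falls on $H^*$ cancel in
the identity
\[
(\LL-2\dx\da)(H^*K)=H^*\LL K .
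\]
Therefore $\M(\LL K,Z)=(-2|u|^2f,0)$. Comparing with \eqref{Mar}, we find
$\LL K=-2|u|^2K$. At $a=0$, this is the equation for $u$.

\smallskip\noindent
\emph{Step 3: The pointwise bound.}
We have $u=\phi(0)-\int_0^\infty f(L-g)\,da$. We also have $f=K+HL$ and
$H(L-g)=\phi-K$. As the kernel of $H$ is symmetric,
\[
\int_0^\infty f(L-g)\,da=\int_0^\infty\big(K(L-g)+L(\phi-K)\big)da
=\int_0^\infty(L\phi-Kg)\,da .
\]
The second bound in (b) now follows from \eqref{var}.
\end{proof}

\section{Non-uniqueness of smooth solutions}\label{SEC:nonunique}

We now prove Theorem \ref{THM:1}\,(ii). Suppose that \eqref{Osgood} fails. Then
$\sum_{n\ge0}8^n/m(2^n)<\infty$, and in particular $m(R)\gtrsim R^3$. The function
\[
h(R)=\max\Big(1,\ \inf_{R'\ge R}\frac{m(R')}{(R')^2}\Big),\qquad R\ge1,
\]
is non-decreasing and satisfies
\begin{equation}\label{hm}
R^2h(R)\les m(R).
\end{equation}
Since $1/h(2^j)\le\sum_{n\ge j}4^{n+1}/m(2^n)$, we also have
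\[
\sum_{j\ge1}\frac1{h(j)}\le\sum_{j\ge0}\frac{2^j}{h(2^j)}
\les\sum_{n\ge0}\frac{8^n}{m(2^n)}<\infty .
\]

\subsection{A null solution of the linear equation}
Let $s$ range over the numbers $(h(j)+n)^2$, for integers $j,n\ge1$, each repeated
$30$ times. Then $\sum_s s^{-1}\le30\sum_j1/h(j)<\infty$. Define
\begin{gather*}
\Phi(z)=\prod_s\Big(1+\frac{iz^2}s\Big)^{-1},\\
\Omega(r)=\frac12\sum_s\log\Big(1+\frac{r^4}{s^2}\Big),\qquad
\tau(r)=\sum_s\frac s{s^2+r^4}.
\end{gather*}
The function $\Phi$ is meromorphic, with poles on the line $e^{i\pi/4}\R$. On
$[0,\infty)$, $\Omega$ is increasing and $\tau$ decreases strictly to $0$. If $R\ge1$
and $r\ge4h(R)$, then at least
$30\lfloor R\rfloor\lfloor r-h(R)\rfloor\ge\frac{15}2Rr$ of the numbers $s$ satisfy
$s\le r^2$. Each of them contributes at least $\frac12\log2$ to $\Omega(r)$. Hence
\begin{equation}\label{Omega}
\Omega(r)\ge\tfrac52Rr\qquad\text{for }R\ge1\text{ and }r\ge4h(R).
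\end{equation}
In particular, $\Omega(r)/r\to\infty$ as $r\to\infty$.

\begin{lemma}\label{LEM:Phi}
Let $z=re^{i\vartheta}$ with $r>0$, and let $\sigma=\sin2\vartheta$.
\begin{itemize}
\item[\textup{(a)}] If $\sigma\le0$, then $|\Phi(z)|\le e^{-\Omega(r)}$.
\item[\textup{(b)}] If $|\sigma|\le\frac14$, then
$|\Phi(z)e^{iz^2t}|\le\exp\big(-\frac34\Omega(r)+\sigma r^2(\tau(r)-t)\big)$.
\item[\textup{(c)}] We have $r^3|\tau'(r)|\le4\Omega(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $y=r^4/s^2$ and $d=2\sqrt y/(1+y)\le1$. Then
\[
|1+iz^2/s|^2=(1+y)(1-d\sigma),
\]
which gives (a). If $|\sigma|\le\frac14$, then $-\log(1-d\sigma)\le d\sigma+d^2\sigma^2$.
Moreover, $d^2\le4y/(1+y)\le4\log(1+y)$. Hence
\[
-\log|1+iz^2/s|\le-\tfrac38\log(1+y)+\sigma r^2\frac s{s^2+r^4}.
\]
Summing in $s$ and using $|e^{iz^2t}|=e^{-\sigma r^2t}$, we obtain (b). Finally,
\[
r^3|\tau'(r)|=4\sum_s\frac{y^{3/2}}{(1+y)^2}\le2\sum_s\frac y{1+y}\le4\Omega(r).
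\qedhere
\]
\end{proof}

Let $\Gamma$ be the boundary of the fourth quadrant, traversed from $-i\infty$ to $0$
and then to $+\infty$. Set
\begin{equation}\label{F}
F(t,x)=\int_\Gamma\Phi(z)\,e^{-zx+iz^2t}\,dz .
\end{equation}

\begin{lemma}\label{LEM:F}
The function $F$ satisfies the hypotheses of Proposition \ref{PROP:Hankel} and vanishes
for $t\le0$. For every $T>0$, it is not identically zero on $(0,T)\times\R$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:Phi}\,(a), $\Phi$ decays faster than any exponential in the closed
fourth quadrant. Hence $F$ is smooth and $\LL F=0$. If $t\le0$, then
$|e^{iz^2t}|\le1$ in this quadrant, and $F(t,x)=0$ by Cauchy's theorem.

For general $t$, we move $\Gamma$ to the hyperbola $\{\ka\eta=-1,\ \ka>0\}$. This is
allowed because $|e^{iz^2t}|\le e^{2|t|}$ between the two curves. On the hyperbola,
$\ka\ge1/|z|$, so that $|e^{-zx}|\les_n(|z|/x)^n$ for $x>0$ and all $n$. This gives the
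required decay of $F$ and its derivatives.

The substitution $\omega=z^2$ gives
\[
\dx F(t,0)=-\frac12\int_\R e^{i\omega t}\prod_s\Big(1+\frac{i\omega}s\Big)^{-1}d\omega .
\]
Thus $-\frac1\pi\dx F(\cdot,0)$ is the probability density of $\sum_sX_s/s$, where the
$X_s$ are independent exponential random variables of mean $1$. This sum lies in
$(0,T)$ with positive probability. Indeed, a sufficiently remote tail is less than
$T/2$ with probability at least $\frac12$ by Markov's inequality, and the finitely many
remaining terms add up to less than $T/2$ with positive probability.
\end{proof}

\subsection{Growth of the nonlinear solution}
Let $u$ be the solution obtained by applying Proposition \ref{PROP:Hankel} to \eqref{F}.
It is smooth, vanishes for $t\le0$, and is nonzero on $(0,T)\times\R$ for every $T>0$.
It remains to bound its growth. For $t>0$ and $R\ge1$, define
\[
\xi=\xi(t,R)=\sup\Big(\{1\}\cup\Big\{r\ge1:\
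\tfrac12\Omega(r)+\tfrac14r^2|t-\tau(r)|\le Rr\Big\}\Big).
\]
By \eqref{Omega}, we have $1\le\xi\le4h(R)$. Informally, $\xi$ is the highest frequency
that is large at time $t$ in the region $x\ge-R$.

\begin{lemma}\label{LEM:mass}
For $t>0$, $R\ge1$, and $x\ge-R$, we have
\[
\int_x^\infty|u(t,y)|^2\,dy+|u(t,x)|\les R\,\xi(t,R)^2 .
\]
\end{lemma}

\begin{proof}
Let $\lambda=3\xi$, $n=\lceil R\xi\rceil$, and
\[
\beta(z)=\Big(\frac z{z+\lambda}\Big)^n .
\]
For $\Re z\ge0$, we have
\begin{equation}\label{beta}
|\beta(z)|\le\min(1,|z|/\lambda)^n,\qquad |1-\beta(z)|\le\min(2,n\lambda/|z|).
\end{equation}
The rational function $1-\beta$ is the Laplace transform of a function $g(b)$ of the
form (polynomial)$\,\times\,e^{-\lambda b}$. By Plancherel's theorem and \eqref{beta},
\[
\|g\|^2\les n\lambda\les R\xi^2 .
\]
For this $g$, the function $\phi$ in Proposition \ref{PROP:Hankel} is
\[
\phi(a)=\int_\Gamma\beta(z)\Phi(z)\,e^{-z(x+a)+iz^2t}\,dz .
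\]
It suffices to show that $|\phi(0)|+\|\phi\|\les1$, uniformly in $t$, $x$, and $R$.

On the imaginary half-axis, the integrand has modulus at most $e^{-\Omega(|z|)}$. This
part of $\Gamma$ therefore contributes $O(1)$ to $|\phi(0)|$, and also to $\|\phi\|$ by
Plancherel's theorem.

We deform the real half-axis. Let $\vartheta_0\in(0,\frac\pi4)$ satisfy
$\sin2\vartheta_0=\frac14$. Let $r_t$ be the solution of $\tau(r_t)=t$, with $r_t=0$ if
$t\ge\tau(0)$. The new contour $\gamma_t$ follows the ray $\arg z=-\vartheta_0$ from $0$
to radius $r_t$, then the arc $|z|=r_t$, and then the ray $\arg z=\vartheta_0$ to
infinity. No pole is crossed, and arcs of large radius are negligible by Lemma
\ref{LEM:Phi}\,(b) and \eqref{Omega}. Since $\tau$ is decreasing, Lemma
\ref{LEM:Phi}\,(b) shows that
\[
\big|\Phi(z)e^{-zx+iz^2t}\big|
\le\exp\Big(Rr-\tfrac34\Omega(r)-\tfrac14r^2|t-\tau(r)|\Big)
\]
for $z\in\gamma_t$ and $r=|z|$. If $r>\xi$, the exponent is at most $-\frac14\Omega(r)$,
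by the definition of $\xi$. If $r\le\xi$, then $|\beta(z)|\le3^{-n}\le e^{-Rr}$ by
\eqref{beta}. In both cases,
\[
\big|\beta(z)\Phi(z)e^{-zx+iz^2t}\big|\le e^{-\Omega(r)/4}.
\]
On $\gamma_t$, we have $\Re z\ge r/2$, so the function $a\mapsto e^{-za}$ has norm at
most $r^{-1/2}$. Hence the contribution of $\gamma_t$ to $|\phi(0)|+\|\phi\|$ is at most
\[
\int_{\gamma_t}\big(1+|z|^{-1/2}\big)e^{-\Omega(|z|)/4}\,|dz|,
\]
which is bounded independently of $r_t$.
\end{proof}

The crude bound $\xi\le4h(R)$ does not suffice for \eqref{class}. The next lemma uses the
fact that each frequency is present only for a short time.

\begin{lemma}\label{LEM:time}
For $R\ge1$ and $T>0$, we have $\int_0^T\xi(t,R)^2\,dt\les T+Rh(R)$.
\end{lemma}

\begin{proof}
Suppose that $2^j<\xi(t,R)\le2^{j+1}$ for some integer $j\ge0$. Then $2^j<4h(R)$. The
supremum defining $\xi$ is attained, so that
\[
\Omega(\xi)\le2R\xi,\qquad|t-\tau(\xi)|\le4R/\xi .
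\]
By Lemma \ref{LEM:Phi}\,(c) and the monotonicity of $\Omega$,
\[
|\tau(2^j)-\tau(\xi)|\le4\Omega(\xi)\int_{2^j}^\infty\frac{dr}{r^3}\le8R\,2^{-j}.
\]
Hence $|t-\tau(2^j)|\le12R\,2^{-j}$. It follows that
\[
\int_0^T\xi^2\,dt\le T+\sum_{j\ge0:\ 2^j<4h(R)}4^{j+1}\cdot24R\,2^{-j}\les T+Rh(R).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}\,\textup{(ii)}]
By Lemmas \ref{LEM:mass} and \ref{LEM:time} and by \eqref{hm},
\[
\int_0^T\int_{-R}^\infty|u|^2\,dx\,dt\les TR+R^2h(R)\les(1+T)\,m(R).
\]
Thus $u\in\U_m(T)$ for every $T>0$. Lemma \ref{LEM:mass} and the bound $\xi\le4h(R)$ also
give $|u(t,x)|\les Rh(R)^2\les R^{-3}m(R)^2$ for $t>0$ and $x\ge-R$.
\end{proof}

\section{Non-existence for periodic data outside $L^2$}\label{SEC:nonexist}

We recall from \cite{BO} that every datum in $L^2(\T)$ has a global solution in
$C(\R;L^2(\T))\cap L^4_{\rm loc}(\R\times\T)$. Viewed on the line, it is a distributional
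solution and satisfies \eqref{class} with $m(R)=R$.

\begin{proof}[Proof of Corollary \ref{COR:1}]
As in Section \ref{SEC:unique}, we may assume \eqref{cubic}. The solutions $u(t,x)$ and
$u(t,x+2\pi)$ have the same initial datum. Both belong to the class defined by
$R\mapsto m(R+2\pi)$, and this function satisfies \eqref{Osgood}. By Theorem
\ref{THM:1}\,(i) they coincide, so $u$ is periodic in $x$.

By Fubini's theorem, there is $t_0\in(0,T)$ with $u(t_0)\in L^3(\T)\subset L^2(\T)$. Let
$v$ be the solution from \cite{BO} with $v(t_0)=u(t_0)$. Theorem \ref{THM:1}\,(i), applied
forward and backward from $t_0$, gives $u=v$ on $[0,T]$. In particular,
$u_0=v(0)\in L^2(\T)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKNS} M.~Ablowitz, D.~Kaup, A.~Newell, H.~Segur,
\emph{The inverse scattering transform -- Fourier analysis for nonlinear problems},
Stud. Appl. Math. 53 (1974).

\bibitem{Ben} C.~Bennewitz,
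\emph{A proof of the local Borg--Marchenko theorem}, Comm. Math. Phys. 218 (2001).

\bibitem{BO} J.~Bourgain,
\emph{Fourier transform restriction phenomena for certain lattice subsets and
applications to nonlinear evolution equations, I}, Geom. Funct. Anal. 3 (1993).

\bibitem{CHKP} L.~Chaichenets, D.~Hundertmark, P.~Kunstmann, N.~Pattakos,
\emph{Knocking out teeth in one-dimensional periodic NLS}, SIAM J. Math. Anal. 51 (2019).

\bibitem{CKV} A.~Chapouto, R.~Killip, M.~Vi\c{s}an,
\emph{Bounded solutions of KdV: uniqueness and the loss of almost periodicity},
arXiv:2209.07501.

\bibitem{Christ} M.~Christ,
\emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation},
arXiv:math/0503366.

\bibitem{CK} A.~Cohen, T.~Kappeler,
\emph{Nonuniqueness for solutions of the Korteweg--de Vries equation},
Trans. Amer. Math. Soc. 312 (1989).

\bibitem{GS} I.~M.~Gel'fand, G.~E.~Shilov,
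\emph{Generalized functions, Vol.~3}, Academic Press, 1967.

\bibitem{Gri} A.~Grigor'yan,
\emph{Analytic and geometric background of recurrence and non-explosion of the Brownian
motion on Riemannian manifolds}, Bull. Amer. Math. Soc. 36 (1999).

\bibitem{GKO} Z.~Guo, S.~Kwon, T.~Oh,
\emph{Poincar\'e--Dulac normal form reduction for unconditional well-posedness of the
periodic cubic NLS}, Comm. Math. Phys. 322 (2013).

\bibitem{GO} Z.~Guo, T.~Oh,
\emph{Non-existence of solutions for the periodic cubic NLS below $L^2$},
Int. Math. Res. Not. (2018).

\bibitem{HGKV} B.~Harrop-Griffiths, R.~Killip, M.~Vi\c{s}an,
\emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$},
Forum Math. Pi 12 (2024), e6.

\bibitem{Has} H.~Hasimoto,
\emph{A soliton on a vortex filament}, J. Fluid Mech. 51 (1972).

\bibitem{Hayman} W.~K.~Hayman,
\emph{Subharmonic functions, Vol.~2}, Academic Press, 1989.

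\bibitem{HS} S.~Herr, V.~Sohinger,
\emph{Unconditional uniqueness results for the nonlinear Schr\"odinger equation},
Commun. Contemp. Math. 21 (2019).

\bibitem{JS} R.~Jerrard, D.~Smets,
\emph{On Schr\"odinger maps from $T^1$ to $S^2$},
Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{Kato} T.~Kato,
\emph{On nonlinear Schr\"odinger equations, II. $H^s$-solutions and unconditional
well-posedness}, J. Anal. Math. 67 (1995).

\bibitem{Klaus} F.~Klaus,
\emph{Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$},
arXiv:2609.29147.

\bibitem{KWXZ} S.~Kotani, Y.~Wang, J.~Xu, S.~Zhang,
\emph{Global flows for the cubic nonlinear Schr\"odinger equation without decay
assumptions}, arXiv:2609.23324.

\bibitem{LY} M.~Luki\'c, G.~Young,
\emph{Uniqueness of solutions of the KdV-hierarchy via Dubrovin-type flows},
arXiv:1910.10237.

\bibitem{OW} T.~Oh, Y.~Wang,
\emph{Normal form approach to the one-dimensional periodic cubic nonlinear
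Schr\"odinger equation in almost critical Fourier--Lebesgue spaces}, arXiv:1811.04868.

\bibitem{Peng} Q.~Peng,
\emph{Sharp non-uniqueness of singular solutions to the one-dimensional periodic cubic
nonlinear Schr\"odinger equation}, arXiv:2608.07866.

\bibitem{Pop} C.~P\"oppe,
\emph{Construction of solutions of the sine-Gordon equation by means of Fredholm
determinants}, Phys. D 9 (1983).

\bibitem{Tack} S.~T\"acklind,
\emph{Sur les classes quasianalytiques des solutions des \'equations aux d\'eriv\'ees
partielles du type parabolique}, Nova Acta Soc. Sci. Upsal. 10 (1936).

\bibitem{Tsuji} M.~Tsuji,
\emph{Potential theory in modern function theory}, Maruzen, 1959.

\bibitem{Tsutsumi} Y.~Tsutsumi,
\emph{$L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups},
Funkcial. Ekvac. 30 (1987).

\bibitem{Tych} A.~Tychonoff,
\emph{Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur}, Mat. Sb. 42 (1935).

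\bibitem{ZS} V.~E.~Zakharov, A.~B.~Shabat,
\emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation
of waves in nonlinear media}, Soviet Phys. JETP 34 (1972).

\bibitem{ZS2} V.~E.~Zakharov, A.~B.~Shabat,
\emph{A scheme for integrating the nonlinear equations of mathematical physics by the
method of the inverse scattering problem, I}, Funct. Anal. Appl. 8 (1974).

\end{thebibliography}

\end{document}
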